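\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amssymb,amsthm,amsmath}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\vin}{v_{\rm in}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}

\title[Inviscid primitive equations with transport noise]
{Pathwise solutions to the inviscid primitive equations with horizontal
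transport noise and Sobolev data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The three-dimensional inviscid primitive equations are ill-posed in Sobolev
spaces, and some of their solutions blow up. We perturb them by a purely
horizontal Stratonovich transport noise of Kraichnan type with a small H\"older
exponent. For every noise intensity and every datum in $H^7$, we construct a
unique maximal pathwise solution and prove its stability with respect to the
datum. If the intensity is large, then with probability close to one the
solution is global and relaxes exponentially to a shear flow. We assume no
viscosity, no analyticity and no Rayleigh condition. The proof combines a cut-off
in an intermediate norm with a quartic functional that propagates vertical
regularity, although nothing dissipates in the vertical direction.
\end{abstract}

\maketitle
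\noindent\textbf{MSC:} 35Q86, 35R60, 60H15, 60H50, 76B03.

\section{Introduction}

We study an ideal fluid in a thin layer, stirred by a random horizontal velocity
field. The model is
\begin{equation}\label{eq1}
\begin{gathered}
dv+(v\cdot\nabla v+w\,\partial_zv)\,dt+\nabla d\mathbf P
+\sqrt\kappa\sum_k\sigma_k\cdot\nabla v\circ dW^k=0,\\
\partial_z\mathbf P=0,\qquad \dv v+\partial_zw=0 .
\end{gathered}
\end{equation}
Here $x\in\T^2$ and $z$ are the horizontal and vertical variables, and $\nabla$
and $\dv$ act on $x$ only. The unknowns are the horizontal velocity $v\in\R^2$,
the vertical velocity $w$, and the time-integrated pressure $\mathbf P$. The
$\sigma_k=\sigma_k(x)$ are horizontal divergence-free fields, the $W^k$ are
independent Brownian motions, and $\kappa>0$ is the noise intensity.

For $\kappa=0$ these are the inviscid primitive equations, also called the
hydrostatic Euler equations. They are a basic model of large-scale oceanic and
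atmospheric flow. Transport noise represents the advection by unresolved eddies,
and each of its terms conserves the kinetic energy.

Since $w$ is recovered from $\dv v$, the system loses one horizontal derivative.
Viscosity compensates for this loss: the equations are globally well-posed with
full viscosity \cite{CT}, and even with horizontal viscosity alone \cite{CLT}.
Without viscosity, some shear flows have unstable modes whose growth rate is
proportional to the horizontal frequency \cite{Re}. As a result the nonlinear
problem is ill-posed in Sobolev spaces \cite{HN,ILT}. Local solutions are known
for analytic data \cite{KTVZ} and, in two dimensions, under the Rayleigh
convexity condition \cite{Br,MW}. Solutions can blow up in finite time
\cite{CINT,Wo}.

The stochastic theory has met the same obstruction. Transport noise has been
treated in the presence of viscosity \cite{BS,AHHS}. In the inviscid case, Hu and
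Lin constructed local solutions with multiplicative noise for analytic data
\cite{HL1}, and under the Rayleigh condition \cite{HL2}. The closest result to
ours is that of Hu, Lin and Liu \cite{HLL}. They showed that a ``random
diffusion'' gives local well-posedness in certain Gevrey classes, and global
existence with high probability. Their noise is not of transport type and does not
conserve the energy. As far as we know, it has remained open whether a transport
noise can make the inviscid equations well-posed for data of finite smoothness.

For other fluid equations two regularizing mechanisms are known. High-frequency
transport noise prevents blow-up of viscous flows with high probability
\cite{FL,Ag}. Spatially rough Kraichnan noise produces dissipation in negative
Sobolev norms \cite{CM,GGM}, and this has been applied to the two-dimensional
Euler equations and related models \cite{CM,BGM,BG,GLP,LT}. In these models the
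noise stirs every space variable.

We answer the question affirmatively in three dimensions, with a Kraichnan noise
that acts only horizontally. The scheme of the proof is the one used by Tahraoui
and Cipriano \cite{TC} for third grade fluids (see also \cite{GV,FL}). The
nonlinearity is cut off in an intermediate norm, which makes the highest order
estimate linear. Existence then follows by compactness, and uniqueness is proved
in a much weaker norm up to a stopping time.

The new difficulty lies in the highest order estimate. The dissipation produced by
the noise is visible only in norms with horizontal weights. Such weights do not
commute with $w\partial_z$, so these norms lose a vertical derivative. The plain
$L^2$ norm of $f=\partial_z^6v$ loses nothing, but it sees no dissipation. Its
growth is governed by $\int\nabla v:f\otimes f$, and $\nabla v$ is only a
distribution, because $v$ is only H\"older continuous in $x$.

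We get around this by estimating $f\otimes f$ itself. The squares $(e\cdot f)^2$
are nonnegative subsolutions of a transport system driven by the same noise, so
they gain horizontal regularity. For them the loss of vertical derivatives is
harmless, since they are bounded in $L^1$ and are only tested against functions
that are regular in $z$. The same functional also gives uniqueness.

Section \ref{Sec2} fixes the functional and stochastic setting, and Section
\ref{Sec3} states the results. In Section \ref{Sec4} we study the cut-off system.
Section \ref{Sec5} contains the stability estimate and the construction of
pathwise solutions. The main theorems are proved in Section \ref{Sec6}.

\section{Framework of the study}\label{Sec2}

Let $\T=\R/2\pi\Z$, with normalized measure. As is customary, we work with
$(x,z)\in\T^2\times\T$, with $v$ even and $w$ odd in $z$. Thus $w$ vanishes on the
walls of the layer $0<z<\pi$.

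We expand functions as $h=\sum_{\ell\in\Z}h_\ell(x)e^{i\ell z}$, and write
$\xi\in\Z^2$ for the horizontal frequency. The vertical average of $h$ is
$\bar h=h_0$, and its horizontal average is $h^\circ$. We set $\tilde h=h-\bar h$
and $h'=h-h^\circ$. The operator $\Delta$ is horizontal,
$\Delta_{x,z}=\Delta+\partial_z^2$, and $(\cdot,\cdot)$ is the $L^2$ pairing.

An $\R^2$-valued field $a$ is \emph{admissible} if it is even in $z$ and
$\dv\bar a=0$. Its coefficients $a_\ell$ are then real. We define
\[
w[a]=-\int_0^z\dv a\,dz',\qquad \cN(a,b)=a\cdot\nabla b+w[a]\,\partial_zb .
\]
The field $(a,w[a])$ is divergence free, and
\begin{equation}\label{Nl}
\cN(a,b)_\ell=\sum_{\ell_1+\ell_2=\ell}
\Big(a_{\ell_1}\cdot\nabla b_{\ell_2}
-\frac{\ell_2}{\ell_1}(\dv a_{\ell_1})\,b_{\ell_2}\Big),
\end{equation}
where the last term is absent if $\ell_1=0$. Let $\mathbb P$ be the Leray projector
on $\T^2$, which fixes constants. The pressure is eliminated by
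$\cP h=\mathbb P\bar h+\tilde h$.

\subsection{The functional setting}
Throughout the paper,
\[
p=100,\qquad s=\tfrac{19}{20},\qquad 0<\alpha\le\tfrac1{100},\qquad \mu=2-2\alpha .
\]
The positive constants $c,C$ are absolute unless a dependence is indicated. In
particular, they do not depend on $\alpha$.

Let $\varphi_j=\varphi(2^{-j}\cdot)$, $j\ge0$, be a smooth radial partition of
unity on $\{|\xi|\ge1\}$, with $\varphi$ supported in $\{1/2\le|\xi|\le2\}$. On
$\T^2$ we use the Sobolev spaces $H^r$, the H\"older spaces
$C^r=B^r_{\infty,\infty}$, and $B^r=B^r_{p,p}$ with
\[
\|u\|_{B^r}^p=|u^\circ|^p+\sum_{j\ge0}2^{jrp}\|\varphi_j(D)u\|_{L^p}^p .
\]
For vector fields, the $p$-th powers are summed over the components. On $\T^3$ we
set
\begin{align*}
\|h\|_{r,q}^2&=\sum_\ell\la\ell\ra^{2q}\|h_\ell\|_{H^r}^2,\\
\|h\|_X&=\sum_\ell\la\ell\ra^2\|h_\ell\|_{C^{9/10}},&
\|h\|_{X_-}&=\sum_\ell\la\ell\ra^2\|h_\ell\|_{C^{-1/10}},\\
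\|h\|_{Y_q}^p&=\sum_\ell\la\ell\ra^{qp}\|h_\ell\|_{B^s}^p,&
\|h\|_{Z_q}^p&=\sum_\ell\la\ell\ra^{qp}\|h_\ell\|_{B^{-1}}^p .
\end{align*}
The space with norm $\|\cdot\|_{r,q}$ is $H^{r,q}$. We abbreviate
\[
\cV=H^{1/2,-2/5},\qquad \cV^*=H^{-1/2,2/5},\qquad Y=Y_3 .
\]
The space $X$ is the completion of the trigonometric polynomials, so it is a
separable Banach algebra. Since $s-2/p>9/10$, the embedding $Y_q\subset X$ is
compact for $q>3-1/p$. Moreover $H^7(\T^3)\subset Y$.

We use three standard product rules on $\T^2$ \cite[Section 2.8]{BCD}:
\begin{itemize}
\item $C^{9/10}$ multiplies $H^r$ and $B^r$ into themselves if $|r|<9/10$;
\item $C^{-1/10}$ multiplies $H^r$ into $H^{-r}$, and $B^r$ into $B^{-r}$, if
$r>1/10$;
\item $H^{9/8}$ multiplies $H^{1/2}$ into itself.
\end{itemize}
In particular,
\begin{align}
\|a\nabla b\|_{B^{-1}}+\|b\nabla a\|_{B^{-1}}
&\le C\|a\|_{C^{9/10}}\|b\|_{B^{1/5}},\label{p1}\\
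\|a\nabla b\|_{H^{-1/2}}+\|b\nabla a\|_{H^{-1/2}}
&\le C\|a\|_{C^{9/10}}\|b\|_{H^{1/2}}.\label{p2}
\end{align}
Peetre's inequality in $\ell$ then gives, on $\T^3$, for $|q|\le2$ and $|r|<9/10$,
\begin{align}
\|ah\|_{r,q}&\le C\Big(\sum_\ell\la\ell\ra^{|q|}\|a_\ell\|_{C^{9/10}}\Big)\|h\|_{r,q}
\le C\|a\|_X\|h\|_{r,q},\label{p3}\\
\|Qh\|_{-1/8,q}&\le C\|Q\|_{X_-}\|h\|_{1/8,q},\label{p4}\\
\|\phi h\|_{\cV}&\le C\|\phi\|_{9/8,2}\|h\|_{\cV}.\label{p5}
\end{align}
We also have $\|\nabla a\|_{X_-}+\|w[a]\|_{X_-}\le C\|a\|_X$. By \eqref{Nl},
\eqref{p1} and \eqref{p4}, the bilinear map $\cN$ is bounded from $X\times X$ to
$H^{-1/8,0}\cap Z_1$.

\begin{lemma}\label{tame}
Let $v$ be smooth and admissible, and let $f=\partial_z^6v$. Then
\begin{align}
\|\cN(v,v)\|_{Z_3}&\le C\|v\|_X\big(\|v\|_Y+\|f\|_{L^2}\big),\label{t1}\\
\|\cN(v,v)\|_{Z_0}&\le C\|v\|_X\|v'\|_{Y_0},\label{t2}
\end{align}
and
\begin{equation}\label{t3}
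\partial_z^6\cN(v,v)=\cN(v,f)+f\cdot\nabla v-6(\dv v)f+F,\qquad
\|F\|_{\cV^*}\le C\|v\|_X\|f\|_{\cV}.
\end{equation}
\end{lemma}

\begin{proof}
In \eqref{Nl} we apply \eqref{p1}, placing the factor with the smaller vertical
frequency in $C^{9/10}$. Young's convolution inequality gives
\[
\|\cN(v,v)\|_{Z_3}\le C\|v\|_X
\Big(\sum_\ell\la\ell\ra^{4p}\|v_\ell\|^p_{B^{1/5}}\Big)^{1/p}.
\]
Since $L^2\subset B^{-1}$ and $\frac23s-\frac13>\frac15$, interpolation yields
\[
\la\ell\ra^4\|v_\ell\|_{B^{1/5}}\le
C\big(\la\ell\ra^3\|v_\ell\|_{B^s}\big)^{2/3}
\big(\la\ell\ra^6\|v_\ell\|_{L^2}\big)^{1/3},
\]
and \eqref{t1} follows.

For \eqref{t2}, we replace $v$ by $v'$ in the factor that carries the horizontal
derivative, and place that factor in $B^{1/5}$. The other factor carries at most
one power of its own vertical frequency.

Finally, by Leibniz's rule and $\partial_zw[v]=-\dv v$, the remainder $F$ in
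\eqref{t3} is a combination of products $\partial_z^iv\,\nabla\partial_z^{6-i}v$
with $1\le i\le5$. If $\ell=\ell_1+\ell_2$, then
\[
\la\ell\ra^{2/5}|\ell_1|^i|\ell_2|^{6-i}\le
C\min(|\ell_1|,|\ell_2|)\,\max(|\ell_1|,|\ell_2|)^{6-2/5}.
\]
So \eqref{p2} and Young's inequality give the bound on $F$.
\end{proof}

\subsection{The stochastic setting}
Let $(W^k)_{k\in\Z^2\setminus\{0\}}$ be independent Brownian motions on a
stochastic basis $(\Omega,\mathcal F,(\mathcal F_t),P)$ satisfying the usual
conditions. Put
\[
a_k=\frac{k^\perp}{|k|},\qquad \theta_k^2=c_\alpha|k|^{-2-2\alpha},
\qquad\text{where $c_\alpha$ is fixed by}\quad\sum_k\theta_k^2=4 .
\]
From each pair $\pm k$ choose one element $k$, and set
\[
\sigma_k=\sqrt2\,\theta_ka_k\cos(k\cdot x),\qquad
\sigma_{-k}=\sqrt2\,\theta_ka_k\sin(k\cdot x).
\]
This is the incompressible Kraichnan noise of H\"older exponent $\alpha$. We have
$c\alpha\le c_\alpha\le C\alpha$. Hence, for $\rho\ge1/2$,
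\begin{equation}\label{sums}
\sum_{|k|\le\rho}\theta_k^2|k|^2\le C\alpha\rho^\mu,\qquad
\sum_{\rho<|k|\le2\rho}\theta_k^2\le C\alpha\rho^{-2\alpha},\qquad
\sum_{|k|>\rho}\theta_k^2\ge c\rho^{-2\alpha}.
\end{equation}
The last bound has no factor $\alpha$, and this is how we exploit the smallness of
$\alpha$. Expansions in the roughness exponent are classical in the physics of the
Kraichnan model \cite{GK}. By the symmetry of the lattice,
\begin{equation}\label{iso}
\tfrac12\sum_{|k|\le\rho}\theta_k^2\,a_k\otimes a_k
=\Big(\tfrac14\sum_{|k|\le\rho}\theta_k^2\Big)I,\qquad
\tfrac12\sum_k\sigma_k\otimes\sigma_k=I .
\end{equation}

The operators $\cT_k=\cP(\sigma_k\cdot\nabla)$ are skew-symmetric on admissible
fields, and they act on each vertical mode separately. The It\^o--Stratonovich
corrector $\cA=\frac12\sum_k\cT_k^2$ is the Fourier multiplier with symbol
\begin{equation}\label{corr}
-\tfrac12\sum_k\theta_k^2(a_k\cdot\xi)^2m(\xi,k),\qquad
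m(\xi,k)=\begin{cases}1,&\ell\neq0,\\ \cos^2\angle(\xi,\xi+k),&\ell=0.\end{cases}
\end{equation}
Terms with $\xi=0$ or $\xi+k=0$ vanish. In particular $\cA=\Delta$ on the modes
$\ell\ne0$. As usual for Kraichnan noise \cite{CM,GGM}, we understand \eqref{eq1}
in It\^o form:
\begin{equation}\label{I}
dv=\big[\kappa\cA v-\cP\cN(v,v)\big]dt-\sqrt\kappa\sum_k\cT_kv\,dW^k,
\qquad v(0)=\vin .
\end{equation}

For a real It\^o process $\mathsf Z$, we write $d\mathsf Z\preceq b\,dt$ if its
drift is at most $b$. A nonnegative process with $d\mathsf Z\preceq0$ is a
supermartingale, so
\begin{equation}\label{max}
P\big(\sup_t\mathsf Z_t\ge\lambda\big)\le \E\mathsf Z_0/\lambda .
\end{equation}

\section{The main results}\label{Sec3}

We make the following assumption on the datum.
\begin{itemize}
\item[$\mathcal H_0$:] $\vin\in H^7(\T^3;\R^2)$ is deterministic and admissible.
\end{itemize}

\begin{definition}
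A \emph{local pathwise solution} of \eqref{I} is a pair $(v,\tau)$ with the
following properties.
\begin{itemize}
\item $\tau$ is an a.s.\ positive stopping time.
\item $v(\cdot\wedge\tau)$ is adapted and admissible, with paths in
$C([0,\infty);X)$.
\item For every admissible trigonometric polynomial $\phi$, a.s.\ for all $t$,
\[
(v(t\wedge\tau)-\vin,\phi)=\int_0^{t\wedge\tau}
\big[\kappa(v,\cA\phi)-(\cN(v,v),\phi)\big]dt'
+\sqrt\kappa\sum_k\int_0^{t\wedge\tau}(v,\cT_k\phi)\,dW^k .
\]
\end{itemize}
\end{definition}

\begin{definition}
A \emph{maximal solution} is a pair $(v,\mathbf t)$ such that $(v,\tau_M)$ is a
local pathwise solution for a sequence of stopping times $\tau_M\uparrow\mathbf t$,
and $\sup_{t<\mathbf t}\|v(t)\|_X=\infty$ a.s.\ on $\{\mathbf t<\infty\}$.
\end{definition}

\begin{theorem}\label{main1}
There is an absolute constant $\alpha_0>0$ such that the following holds for all
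$\alpha\in(0,\alpha_0]$ and all $\kappa>0$.
\begin{enumerate}
\item Under $\mathcal H_0$, problem \eqref{I} has a maximal solution
$(v,\mathbf t)$. Almost surely, $\|v\|_Y+\|\partial_z^6v\|_{L^2}$ is locally
bounded on $[0,\mathbf t)$. Every local pathwise solution with the same datum is a
restriction of $v$.
\item Let $(v^1,\tau)$ and $(v^2,\tau)$ be local pathwise solutions whose data
satisfy $\mathcal H_0$, and assume $\|v^i\|_X\le M$ on $[0,\tau]$. Then for all
$t\ge0$,
\begin{equation}\label{stab}
\E\big[1_{\{t<\tau\}}\|v^1(t)-v^2(t)\|_{L^2}^4\big]
\le Ce^{C(M,\kappa)t}\,\|\vin^1-\vin^2\|_{L^4}^4 .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{theorem}\label{main2}
In the setting of Theorem \ref{main1}, with probability at least
\[
1-C\big(\|\vin\|_{H^7}/\kappa\big)^3
\]
we have $\mathbf t=\infty$, and there is a random shear flow $U=U(z)$ such that
\[
\|v(t)-U\|_{L^2}\le C\kappa e^{-c\kappa t}\qquad\text{for all }t\ge0 .
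\]
\end{theorem}

\begin{remark}
The term $\kappa\cA v$ in \eqref{I} is not a viscosity. We obtain $v$ as the limit
in probability of smooth solutions of \eqref{eq1} with finitely many Stratonovich
modes and a viscosity that tends to zero; see \eqref{approx} and Lemma
\ref{strong}. The spatial dependence of the noise is essential, since a noise that
is constant in $x$ is removed by a random translation.
\end{remark}

\begin{remark}
We do not claim that $v(t)$ stays in $H^7$. Kraichnan noise destroys horizontal
smoothness even for passive scalars \cite{DGP}. We have not tried to optimize
$\alpha_0$ or the number of derivatives.
\end{remark}

If $v$ solves \eqref{I}, then $\kappa^{-1}v(t/\kappa)$ solves it with intensity
$1$, datum $\vin/\kappa$, and Brownian motions $\sqrt\kappa\,W^k(t/\kappa)$.
\emph{From now on we take $\kappa=1$.}

The proof has three steps. First we cut off the nonlinearity in the norm of $X$,
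and bound smooth approximations by two functionals. One controls the horizontal
regularity and the other the vertical regularity. Next we use the second
functional to prove \eqref{stab}, which turns convergence in law into convergence
in probability. Finally we remove the cut-off, and show that for small data it is
never activated with high probability.

\section{The cut-off system}\label{Sec4}

Fix a smooth function $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$
on $[2,\infty)$. For $M>0$ let $\chi_M(v)=\chi(\|v\|_X/M)$, and consider
\begin{equation}\label{cut}
dv=\big[\cA v-\chi_M(v)\cP\cN(v,v)\big]dt-\sum_k\cT_kv\,dW^k,\qquad v(0)=\vin .
\end{equation}
With $J_n=e^{\Delta_{x,z}/n}$, we approximate this system by
\begin{equation}\label{approx}
\begin{gathered}
dv^n=\big[(\cA+\tfrac1n\Delta_{x,z})v^n-\chi_M(v^n)\cP\cN(v^n,v^n)\big]dt
-\sum_{|k|\le n}\cT_kv^n\,dW^k,\\ v^n(0)=J_n\vin .
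\end{gathered}
\end{equation}
In Stratonovich form, \eqref{approx} has the noise modes $|k|\le n$ and the viscous
operator $\frac12\sum_{|k|>n}\cT_k^2+\frac1n\Delta_{x,z}$, whose coefficients are
$O(n^{-2\alpha})$.

\begin{theorem}\label{mart}
Assume $\mathcal H_0$, and let $\alpha$ be small enough. Then the laws of $v^n$ are
tight on $C([0,\infty);X)$. If $(v^{n_i},v^{n_i'},W)$ converges in law, with
$n_i,n_i'\to\infty$, then the limit consists of two solutions of \eqref{cut} on one
stochastic basis, driven by the same Brownian motions.
\end{theorem}

The proof is given in Subsection \ref{comp}.

\subsection{Approximation}
We also need the linear problem with an admissible source $S$,
\begin{equation}\label{lin}
dh=\big[(\cA+\tfrac1n\Delta_{x,z})h+S\big]dt-\sum_{|k|\le n}\cT_kh\,dW^k .
\end{equation}
A solution is called \emph{smooth} if its paths are continuous in $H^b(\T^3)$ for
every $b$.

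\begin{lemma}
Problem \eqref{approx} has a unique global smooth solution. So does \eqref{lin}, if
$h(0)$ is smooth and $S$ is progressively measurable and bounded in every
$H^b(\T^3)$.
\end{lemma}

\begin{proof}
Let $b\ge7$ be an integer. The commutator of $\cT_k$ with $(1-\Delta_{x,z})^{b/2}$
has order $b$. Therefore
\[
2(\cA h,h)_{H^b}+\sum_{|k|\le n}\|\cT_kh\|_{H^b}^2
\le C(n,b)\|h\|_{H^{b+1}}\|h\|_{H^b},
\]
and \eqref{lin} is coercive in the triple $H^{b+1}\subset H^b\subset H^{b-1}$. The
variational theory \cite{KR} gives a unique solution of \eqref{lin}. It also covers
a globally Lipschitz drift $H^b\to H^{b-1}$.

The nonlinearity in \eqref{approx} is Lipschitz from bounded sets of $H^b$ to
$H^{b-1}$. So \eqref{approx} has a unique solution until its $H^b$ norm explodes.
Put $\delta=1/(2b+2)$. Moser's product estimate and interpolation give
\[
\|\cN(v,v)\|_{H^{b-1}}\le C(b)\|v\|_{W^{1,\infty}}\|v\|_{H^b}
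\le C(b)\|v\|_{C^{9/10}(\T^3)}^{1-\delta}\|v\|_{L^2}^{2\delta}
\|v\|_{H^{b+1}}^{1-\delta}.
\]
On the support of $\chi_M$ this is at most $C(b,M)\|v\|_{H^{b+1}}^{1-\delta}$. Hence
$d\|v^n\|_{H^b}^2\preceq C(n,b,M)(1+\|v^n\|_{H^b}^2)\,dt$, and there is no explosion.
\end{proof}

\subsection{Horizontal estimates}
In the next two lemmas $u$ is a real function on $\T^2$. In the \emph{scalar case}
we take $\Pi=I$ and $m=1$. In the \emph{solenoidal case} $u$ is a divergence-free
field, $\Pi=\mathbb P$ and $m=\cos^2\angle(\xi,\xi+k)$. In both cases
$\cT_k=\Pi(\sigma_k\cdot\nabla)$, and $\cA$ is given by \eqref{corr}.

The first lemma is a periodic version, for small $\alpha$, of the anomalous
regularization estimate of \cite{CM,GGM}.

\begin{lemma}\label{neg}
Let $\gamma\in\{\frac18,\frac12,\frac34\}$. If $\alpha$ is small enough, then for
$u\in H^{1-\gamma}$,
\[
2(\cA u,u)_{H^{-\gamma}}+\sum_k\|\cT_ku\|_{H^{-\gamma}}^2
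\le-c\|u'\|_{H^{1-\alpha-\gamma}}^2 .
\]
In particular, $\sum_k\|\cT_ku\|_{H^{-\gamma}}^2\le C\|u\|^2_{H^{1-\gamma}}$.
\end{lemma}

\begin{proof}
Let $\varrho(\xi)=\la\xi\ra^{-2\gamma}$. The left side equals
\[
\sum_{\xi\ne0}|\hat u(\xi)|^2\sum_k\theta_k^2(a_k\cdot\xi)^2m(\xi,k)
\big[\varrho(\xi+k)-\varrho(\xi)\big].
\]
For $|k|\le|\xi|/2$ we have $m=1+O(|k|^2/|\xi|^2)$. Pairing $k$ with $-k$ cancels
the first order term of the bracket. By \eqref{sums}, these modes contribute at
most $C\alpha|\xi|^\mu\varrho(\xi)$ to the inner sum.

For $|k|>|\xi|/2$, put $\eta=\xi+k$, so that $|k|\ge c(|\xi|+|\eta|)$. As
$0<\gamma<1$, the terms containing $\varrho(\xi+k)$ contribute at most
\[
C\alpha|\xi|^\mu\sum_\eta\frac{\varrho(\eta)}{(|\xi|+|\eta|)^2}
\le C\alpha|\xi|^\mu\varrho(\xi).
\]
In the remaining negative terms we keep only the $k$ with
$\angle(k,\xi)\in[\pi/6,\pi/3]$. For them $(a_k\cdot\xi)^2m\ge|\xi|^2/16$. For large
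$\rho$, this sector contains at least $c\rho^2$ lattice points with
$\rho<|k|\le2\rho$. Summing over dyadic $\rho\ge C|\xi|$, we get a contribution of
at most $-c|\xi|^\mu\varrho(\xi)$, with no factor $\alpha$.
\end{proof}

The second lemma gives dissipation in a norm of positive regularity. Write
$u_j=\varphi_j(D)u$ and $s_1=s+\mu/p$, so that $0.95\le s_1\le0.97$. In the
solenoidal case, the integrals below are summed over the two components.

\begin{lemma}\label{besov}
If $\alpha$ is small enough, then for smooth $u$,
\[
\sum_{j\ge0}2^{jsp}\int_{\T^2}\Big[u_j^{p-1}\cA u_j
+\frac{p-1}2\,u_j^{p-2}\sum_k\big(\varphi_j(D)\cT_ku\big)^2\Big]
\le-c\|u'\|_{B^{s_1}}^p .
\]
\end{lemma}

\begin{proof}
Set
\[
\lambda_j=\tfrac14\sum_{|k|>2^{j+3}}\theta_k^2\ge c2^{-2\alpha j},\qquad
\mathsf e_j=\sum_{i\ge0}\min(1,2^{i-j})\|u_i\|_{L^p}.
\]
We use repeatedly that a symbol supported in a ball of radius $C2^j$, whose
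derivatives of order $b\le3$ are bounded by $A2^{-jb}$, has norm at most $CA$ on
$L^p$.

\emph{Step 1: the It\^o term.} Let $\Pi_j=\varphi_j\Pi$. This symbol is smooth,
real and even. For fixed $k$ and for $y\in\R^2$, let $\psi_k(y)$ be the function
$\Pi_j(D+y)(a_k\cdot\nabla u)$. For each component we have, pointwise in $x$,
\[
\sum_k\big(\varphi_j(D)\cT_ku\big)^2=\sum_k\theta_k^2|\psi_k(k)|^2,\qquad
\psi_k(0)=a_k\cdot\nabla u_j .
\]

Suppose first that $|k|\le2^{j+3}$. For $|y|\le|k|$, only the blocks $u_i$ with
$i\le j+4$ enter $\psi_k(y)$. Hence
$\|\nabla_y^b\psi_k(y)\|_{L^p}\le C2^{j(1-b)}\mathsf e_j$ for $b\le2$. Since
$\psi_k(-y)=\overline{\psi_k(y)}$, the function $|\psi_k(y)|^2$ is even in $y$.
Taylor's formula therefore gives
\[
\big\||\psi_k(k)|^2-(a_k\cdot\nabla u_j)^2\big\|_{L^{p/2}}\le C|k|^2\mathsf e_j^2 .
\]

Suppose next that $2^l<|k|\le2^{l+1}$ with $l\ge j+3$. As $a_k\cdot k=0$,
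\[
|\psi_k(k)|=\big|\Pi_j(D)\,a_k\cdot\nabla(e^{ik\cdot x}u)\big|,
\]
and only the blocks with $|i-l|\le2$ enter. So
$\|\psi_k(k)\|_{L^p}\le C2^j\sum_{|i-l|\le2}\|u_i\|_{L^p}$.

Summing over $k$ with \eqref{sums} and \eqref{iso}, we obtain
\begin{equation}\label{b1}
\tfrac12\sum_k\big(\varphi_j(D)\cT_ku\big)^2=(1-\lambda_j)|\nabla u_j|^2+R_j,
\qquad\|R_j\|_{L^{p/2}}\le C\alpha2^{\mu j}\mathsf e_j^2 .
\end{equation}

\emph{Step 2: the corrector.} In the scalar case $\cA=\Delta$. In the solenoidal
case, $\cA=\Delta+\frac12\sum_k\theta_k^2\,r_k(D)$ with
\[
r_k(\xi)=(a_k\cdot\xi)^2\sin^2\angle(\xi,\xi+k)
=\frac{|k|^2(a_k\cdot\xi)^4}{|\xi|^2|\xi+k|^2}.
\]
We distinguish three ranges of $k$.
\begin{itemize}
\item If $|k|\le2^{j-3}$, the symbol estimate gives
$\|r_k(D)u_j\|_{L^p}\le C|k|^2\|u_j\|_{L^p}$.
\item If $2^{j-3}<|k|\le2^{j+3}$, we write
\[
r_k(D)u_j=-\mathbb P\,a_k\cdot\nabla\big[e^{-ik\cdot x}(I-\mathbb P)
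(e^{ik\cdot x}a_k\cdot\nabla u_j)\big].
\]
The same bound follows from Bernstein's inequality and the boundedness of
$\mathbb P$ on $L^p$.
\item If $|k|>2^{j+3}$, then $r_k(\xi)=(a_k\cdot\xi)^4/|\xi|^2$ up to a symbol whose
norm on the $j$-th block is at most $C2^{3j}/|k|$.
\end{itemize}
By \eqref{sums}, the first two ranges and the error in the third contribute at most
$C\alpha2^{\mu j}\|u_j\|_{L^p}$.

The average of $(a_k\cdot\xi)^4$ over the direction of $k$ is $\frac38|\xi|^4$.
Comparing the lattice sum with the integral, we see that
\[
\sum_{|k|>2^{j+3}}\theta_k^2\Big[(a_k\cdot\xi)^4-\tfrac38|\xi|^4\Big]
\]
is a quartic form in $\xi$ with coefficients $O(\alpha2^{-2\alpha j})$. In both
cases we conclude that
\begin{equation}\label{b2}
\|\cA u_j-(1-\beta\lambda_j)\Delta u_j\|_{L^p}\le C\alpha2^{\mu j}\|u_j\|_{L^p},
\end{equation}
with $\beta=0$ in the scalar case and $\beta=\frac34$ in the solenoidal case.

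\emph{Step 3: summation.} We use the Bernstein-type inequality (see \cite{Da})
\[
\int u_j^{p-2}|\nabla u_j|^2\ge c2^{2j}\int u_j^p .
\]
It follows from
$\int u_j^p=-(p-1)\int u_j^{p-2}\nabla u_j\cdot\nabla\Delta^{-1}u_j$ by H\"older's
inequality. By \eqref{b1}, \eqref{b2} and an integration by parts, the $j$-th
integral in the statement is at most
\[
-(p-1)(1-\beta)\lambda_j\int u_j^{p-2}|\nabla u_j|^2+C\alpha2^{\mu j}\mathsf e_j^p
\le2^{\mu j}\big(-c\|u_j\|_{L^p}^p+C\alpha\,\mathsf e_j^p\big).
\]
Since $s_1$ stays away from $0$ and $1$, Young's convolution inequality gives
$\sum_j2^{js_1p}\mathsf e_j^p\le C\|u'\|_{B^{s_1}}^p$. This proves the lemma for
small $\alpha$.
\end{proof}

We now fix $\alpha_0\le1/100$ so that Lemmas \ref{neg} and \ref{besov} hold for all
$\alpha\le\alpha_0$. No further restriction on $\alpha$ is needed.

\begin{lemma}\label{Ylin}
Every smooth solution of \eqref{lin} satisfies, for $q\ge0$,
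\[
d\|h'\|_{Y_q}^p\preceq\big[-c\|h'\|_{Y_q}^p+C\|S\|_{Z_q}^p\big]dt,\qquad
d\|h^\circ\|_{Y_q}^p\preceq C\|h^\circ\|_{Y_q}^{p-1}\|S\|_{Z_q}\,dt .
\]
\end{lemma}

\begin{proof}
We apply It\^o's formula and Lemma \ref{besov} to each $h_\ell$. The term
$\frac1n\Delta_{x,z}$ and the omission of the modes $|k|>n$ can only decrease the
drift. By H\"older's inequality, the source contributes at most
$p\|h'_\ell\|_{B^{s_1}}^{p-1}\|S_\ell\|_{B^{s_1-\mu}}$, and $s_1-\mu\le-1$. Young's
inequality and summation over $\ell$ give the first bound. The second follows from
$\partial_th^\circ=\frac1n\partial_z^2h^\circ+S^\circ$.
\end{proof}

\subsection{Vertical estimates}
Let $h$ be admissible. For $e\in\{(1,0),(0,1),(1,1)\}$ put
\[
g_e=(e\cdot\tilde h)^2,\qquad g=(g_e)_e .
\]
Each entry of $\tilde h\otimes\tilde h$ is a linear combination of the $g_e$. Define
\[
E_0=\|h\|_{L^2}^2,\qquad E_1=\|h\|_{-1/8,-2/3}^2,\qquad E_2=\|g\|_{-3/4,-2}^2,
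\]
and
\[
\cE(h)=E_0^2+E_0E_1+E_2,\qquad
\cD(h)=E_0\|h'\|_{5/6,-2/3}^2+\|g'\|_{1/5,-2}^2 .
\]
Then $\|h\|_{L^2}^4\le\cE(h)\le C\|h\|_{L^4}^4$.

Let $K_1$ and $K_2$ be the Fourier multipliers with symbols
$\la\xi\ra^{-1/4}\la\ell\ra^{-4/3}$ and $\la\xi\ra^{-3/2}\la\ell\ra^{-4}$. The
derivative of $\cE$ at $h$ in the direction $S$ is
\[
\Gamma(h,S)=2(2E_0+E_1)(S,h)+2E_0(S,K_1h)
+4\sum_e\big(e\cdot\tilde S,(e\cdot\tilde h)K_2g_e\big).
\]

\begin{lemma}\label{Elin}
There is $c_0>0$ such that every smooth solution of \eqref{lin} satisfies
\[
d\cE(h)\preceq\big[-c_0\cD(h)+\Gamma(h,S)\big]dt .
\]
\end{lemma}

\begin{proof}
Since the $\cT_k$ are skew-symmetric, $E_0$ has no martingale part and
$\dot E_0\le2(S,h)$. Lemma \ref{neg} with $\gamma=\frac18$, applied to each vertical
mode, gives
\[
dE_1\preceq\big[-c\|h'\|_{5/6,-2/3}^2+2(S,K_1h)\big]dt .
\]
This takes care of $E_0^2+E_0E_1$.

The equation for $u=e\cdot\tilde h$ contains no projection. By It\^o's formula and
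\eqref{iso}, $g_e=u^2$ solves
\[
dg_e=\big[(\Delta+\tfrac1n\Delta_{x,z})g_e+2u\,e\cdot\tilde S-\mathsf d\big]dt
-\sum_{|k|\le n}\sigma_k\cdot\nabla g_e\,dW^k,
\]
where
\[
\mathsf d=\sum_{|k|>n}(\sigma_k\cdot\nabla u)^2+\tfrac2n|\nabla_{x,z}u|^2\ge0 .
\]
The kernel of $K_2$ is a product of periodized Bessel kernels, so it is positive.
Hence $(\mathsf d,K_2g_e)\ge0$. The scalar case of Lemma \ref{neg} with
$\gamma=\frac34$ now gives
\[
dE_2\preceq\Big[-c\|g'\|_{1/5,-2}^2
+4\sum_e\big(e\cdot\tilde S,(e\cdot\tilde h)K_2g_e\big)\Big]dt .\qedhere
\]
\end{proof}

The next lemma is deterministic and is the core of the argument. It shows that
$\cD$ absorbs a transport term and a potential, both with distributional
coefficients.

\begin{lemma}\label{core}
Let $h,a\in X$ and $S\in H^{-1/8,0}$ be admissible. Assume that
\[
\tilde S=-\cN(a,\tilde h)+Q\tilde h+F
\]
for a matrix field $Q$, with
\[
\|a\|_X+\|Q\|_{X_-}\le M,\qquad
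\|F\|_{\cV^*}+\|\bar S\|_{H^{-1/2}}\le M\|h\|_{\cV}.
\]
Then
\[
\Gamma(h,S)\le c_0\cD(h)+C(M+M^{20})\|h\|_{L^2}^4 .
\]
\end{lemma}

\begin{proof}
Put
\[
\mathsf n=\|h\|_{L^2}+\|h\|_{\cV},\qquad
\mathsf g_1=E_0+\|g\|_{1/8,-2},\qquad \mathsf g_2=E_0+\|g\|_{-3/8,-2}.
\]
The Fourier coefficients of $g$ are bounded by $\|g\|_{L^1}\le CE_0$, so
\begin{equation}\label{L1}
\|g\|_{-9/8,-1}\le CE_0 .
\end{equation}
The vertical averages satisfy
$|(\bar S,\bar h)|+|(\bar S,K_1\bar h)|\le CM\mathsf n^2$. It remains to estimate
the terms that contain $\tilde S$.

\emph{Step 1: the term with $K_1$.} We have $\|K_1h\|_{1/4,4/3}=\|h\|_{L^2}$ and
$\|K_1h\|_{1/2,2/5}\le\|h\|_{\cV}$. By interpolation,
$\|h\|_{1/8,-1/10}\le\mathsf n$. From \eqref{p3} and \eqref{p4},
\[
\|a\cdot\nabla\tilde h\|_{-1/2,-2/5}
+\|w[a]\partial_z\tilde h\|_{-1/8,-11/10}
+\|Q\tilde h\|_{-1/8,-1/10}\le CM\mathsf n .
\]
Each of these terms, and also $F$, can therefore be paired with $K_1\tilde h$. This
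gives $|(\tilde S,K_1\tilde h)|\le CM\mathsf n^2$.

\emph{Step 2: the terms tested against $\tilde h$.} Let $\phi\in X$ be scalar. Since
$(a,w[a])$ is divergence free,
\[
2\big(e\cdot\cN(a,\tilde h),(e\cdot\tilde h)\phi\big)
=-\big(g_e,\;a\cdot\nabla\phi+w[a]\partial_z\phi\big).
\]
This holds for smooth functions and extends by density in $X$. Moreover,
$(e\cdot Q\tilde h,(e\cdot\tilde h)\phi)$ is a linear combination of the pairings
$(g_{e'},Q_{ij}\phi)$.

We estimate $a\cdot\nabla\phi$ in $H^{1/4,2}$ by \eqref{p3}. We estimate
$w[a]\partial_z\phi$ and $Q\phi$ in $H^{-1/8,2}$ by \eqref{p4}. For the term with
$F$ we use \eqref{p5}. The result is
\begin{equation}\label{test}
\big|\big(e\cdot\tilde S,(e\cdot\tilde h)\phi\big)\big|
\le CM\Big[\mathsf g_1\big(\|\nabla\phi\|_{1/4,2}+\|\phi\|_{1/8,3}\big)
+\mathsf n^2\|\phi\|_{9/8,2}\Big].
\end{equation}
Taking $\phi=1$ gives $|(\tilde S,\tilde h)|\le CM(\mathsf g_1+\mathsf n^2)$. For
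$\phi=K_2g_e$ we have
\[
\|\nabla\phi\|_{1/4,2}\le\|g\|_{-1/4,-2}\le\mathsf g_1,\qquad
\|\phi\|_{9/8,2}\le\mathsf g_2,\qquad
\|\phi\|_{1/8,3}\le\|g\|_{-11/8,-1}\le CE_0 .
\]
In the last bound, the vertical derivative lost to $w[a]\partial_z$ is recovered
from \eqref{L1}. Since $E_1\le E_0\le\min(\mathsf g_1,\mathsf g_2)$, we obtain
\begin{equation}\label{Gam}
|\Gamma(h,S)|\le CM\big(\mathsf g_1^2+\mathsf n^2\mathsf g_2\big).
\end{equation}

\emph{Step 3: interpolation.} We may assume $E_0>0$. Let $\Theta=E_0^2+\cD(h)$. The
horizontal averages of $h$ and $g$ are controlled by $E_0$ and \eqref{L1}, so
\[
E_0\|h\|_{5/6,-2/3}^2+\|g\|_{1/5,-2}^2\le C\Theta .
\]
We interpolate $g$ between $H^{-9/8,-2}$ and $H^{1/5,-2}$, using
\[
\tfrac18\le-\tfrac1{20}\cdot\tfrac98+\tfrac{19}{20}\cdot\tfrac15,\qquad
-\tfrac38\le-\tfrac25\cdot\tfrac98+\tfrac35\cdot\tfrac15 .
\]
We interpolate $h$ between $L^2$ and $H^{5/6,-2/3}$, using
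$(\frac12,-\frac25)=\frac35(\frac56,-\frac23)$. This gives
\[
\mathsf g_1\le CE_0^{1/20}\Theta^{19/40},\qquad
\mathsf g_2\le CE_0^{2/5}\Theta^{3/10},\qquad
\mathsf n^2\le CE_0^{-1/5}\Theta^{3/5}.
\]
As $E_0\le\Theta^{1/2}$, the estimate \eqref{Gam} becomes
$|\Gamma|\le CME_0^{1/10}\Theta^{19/20}$. Young's inequality finishes the proof.
\end{proof}

\subsection{A priori estimates}

\begin{lemma}\label{apriori}
Let $\varepsilon=\|\vin\|_{H^7}$. There is $\Lambda=C(M+M^p)$ such that, for all $n$
and all $\rho>\varepsilon$,
\[
P\Big(\|v^n(t)\|_Y+\|\partial_z^6v^n(t)\|_{L^2}\le2\rho e^{\Lambda t}
\ \text{ for all }t\ge0\Big)\ge1-C(\varepsilon/\rho)^3 .
\]
\end{lemma}

\begin{proof}
We may assume $\varepsilon>0$. The field $f=\partial_z^6v^n$ solves \eqref{lin} with
$S=-\chi_M(v^n)\partial_z^6\cN(v^n,v^n)$, and $\bar f=\bar S=0$. By \eqref{t3} and
the cut-off, the hypotheses of Lemma \ref{core} hold with $a=\chi_M(v^n)v^n$ and
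with $CM$ in place of $M$. Lemma \ref{Elin} then gives the first inequality below.
Lemma \ref{Ylin} and \eqref{t1} give the second:
\[
d\cE(f)\preceq\Lambda\cE(f)\,dt,\qquad
d\|v^n\|_Y^p\preceq\Lambda\big(\|v^n\|_Y^p+\|f\|_{L^2}^p\big)dt .
\]
Initially $\cE(f)\le C\varepsilon^4$ and $\|v^n\|_Y\le C\varepsilon$.

Let $\eta=\varepsilon^{1/4}\rho^{3/4}\le\rho$, and let $\tau$ be the first time at
which $\cE(f)\ge\eta^4e^{\Lambda t}$. By \eqref{max},
\[
P(\tau<\infty)\le C(\varepsilon/\eta)^4=C(\varepsilon/\rho)^3 .
\]
Before $\tau$ we have $\|f\|_{L^2}\le\eta e^{\Lambda t/4}$. Hence the process
$e^{-p\Lambda t}\|v^n\|_Y^p+\eta^pe^{-\Lambda t}$, stopped at $\tau$, has nonpositive
drift. By \eqref{max}, it reaches $\rho^p$ with probability at most
$C(\eta/\rho)^p\le C(\varepsilon/\rho)^3$.
\end{proof}

\subsection{Compactness and proof of Theorem \ref{mart}}\label{comp}
Fix $T$, and stop $v^n$ when its $Y$ norm reaches a level $L$. The drift of the
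stopped process is bounded in $H^{-2,0}$ uniformly in $n$, and
$\sum_k\|\cT_kv\|_{-1,0}^2\le C\|v\|_{L^2}^2$. By the Burkholder--Davis--Gundy
inequality and Kolmogorov's criterion, the stopped processes are bounded in
probability in $C^{1/8}([0,T];H^{-2,0})$.

Bounded sets of $L^\infty(0,T;Y)\cap C^{1/8}([0,T];H^{-2,0})$ are relatively compact
in $C([0,T];X)$, because $Y\subset X$ is compact. By Lemma \ref{apriori}, the
probability that the stopping occurs before $T$ tends to zero as $L\to\infty$,
uniformly in $n$. This proves tightness.

To identify the limit, let $\phi$ be an admissible trigonometric polynomial. The
process $(v^n,\phi)$ minus the integral of its drift is a martingale. Its quadratic
variation is $\int\sum_{|k|\le n}(v^n,\cT_k\phi)^2dt$, and its covariation with $W^k$
is $\int(v^n,\cT_k\phi)\,dt$ for $|k|\le n$.

The drift and the integrands converge when $v^n$ converges in $C([0,\infty);X)$.
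They are uniformly bounded, because of the cut-off and the energy inequality
$\|v^n(t)\|_{L^2}\le\|\vin\|_{L^2}$. So these martingale properties pass to the limit,
for both components, in the filtration generated by the limiting triple. The
limiting martingale differs from $\sum_k\int(v,\cT_k\phi)\,dW^k$ by a continuous
martingale with zero quadratic variation. Hence both components solve \eqref{cut}.
\qed

\section{The pathwise solution}\label{Sec5}

\subsection{Local stability and pathwise uniqueness}

\begin{lemma}\label{stability}
Estimate \eqref{stab} holds on any stochastic basis. Consequently, two local
pathwise solutions $(v^1,\tau^1)$ and $(v^2,\tau^2)$ with the same datum coincide on
$[0,\tau^1\wedge\tau^2]$.
\end{lemma}

\begin{proof}
Fix $T$, and let $y=v^1-v^2$. On $[0,\tau]$,
\[
dy=(\cA y+S)\,dt-\sum_k\cT_ky\,dW^k,\qquad
S=-\cP\big[\cN(v^1,y)+\cN(y,v^2)\big].
\]
We set $S=0$ after $\tau$. Then $S$ is bounded in $H^{-1/8,0}\cap Z_1$ by $CM^2$.

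\emph{Step 1: the structure of $S$.} The vertical average of the bracket is
\[
L=\dv\overline{(v^1\otimes y+y\otimes v^2)} .
\]
Thus $\bar S=-\mathbb PL$, and
\[
\tilde S=-\cN(v^1,\tilde y)-\tilde y\cdot\nabla v^2+F,\qquad
F=L-v^1\cdot\nabla\bar y-\bar y\cdot\nabla v^2-w[y]\partial_zv^2 .
\]
We have $\|\bar y\|_{H^{1/2}}+\|w[y]\|_{\cV^*}\le C\|y\|_{\cV}$. So \eqref{p3} and
\eqref{p4} give $\|L\|_{H^{-1/2}}+\|F\|_{\cV^*}\le CM\|y\|_{\cV}$. By Lemma
\ref{core},
\begin{equation}\label{s1}
-c_0\cD(y)+\Gamma(y,S)\le C(M)\,\cE(y)\qquad\text{on }[0,\tau].
\end{equation}

\emph{Step 2: smooth approximation of $y$.} Lemma \ref{Elin} does not apply directly
to $y$, which is not smooth. Let $y^n$ be the smooth solution of \eqref{lin} with
source $J_nS$ and datum $J_ny(0)$. By Lemma \ref{Ylin},
\begin{equation}\label{s2}
\sup_n\,\sup_{t\le T}\E\|y^n(t)\|_{Y_1}^p<\infty .
\end{equation}
On $[0,\tau]$, the difference $u=y-y^n$ solves
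\[
du=\big[\cA u-\tfrac1n\Delta_{x,z}y^n+S-J_nS\big]dt
-\sum_{|k|\le n}\cT_ku\,dW^k-\sum_{|k|>n}\cT_ky\,dW^k .
\]
We apply It\^o's formula to each Fourier coefficient, take expectations, and sum
with the weight $\la\xi\ra^{-1}$. The series converge absolutely, since $u$ is
square integrable with values in $H^{1/2,1}$. By Lemma \ref{neg} with
$\gamma=\frac12$,
\begin{multline*}
\E\|u(t\wedge\tau)\|^2\le\|u(0)\|^2\\
+\E\int_0^{t\wedge\tau}\Big[\|u\|^2+\|S-J_nS\|^2+\tfrac1n\|\nabla_{x,z}y\|^2
+\sum_{|k|>n}\|\cT_ky\|^2\Big]dt',
\end{multline*}
where all norms are those of $H^{-1/2,0}$. By dominated convergence and Gronwall's
lemma, $y^n\to y$ in $L^2(\Omega_\tau;H^{-1/2,0})$, where
$\Omega_\tau=\{(\omega,t):t<\tau\wedge T\}$.

Let $\mathcal W$ be the Banach algebra with norm $\sum_\ell\|h_\ell\|_{C^{7/8}}$. Both
$X$ and $Y_1$ embed compactly into $\mathcal W$. So \eqref{s2}, the bound
$\|y\|_X\le2M$ and Ehrling's lemma give convergence in measure in $\mathcal W$. Since
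$p>4$, it follows that
\begin{equation}\label{s3}
y^n\to y\qquad\text{in }L^4(\Omega_\tau;\mathcal W).
\end{equation}

\emph{Step 3: passage to the limit.} Lemma \ref{Elin}, localization and Fatou's
lemma give
\[
\E\big[1_{\{t<\tau\}}\cE(y^n(t))\big]\le C\|y(0)\|_{L^4}^4
+\E\int_0^{t\wedge\tau}\big[-c_0\cD(y^n)+\Gamma(y^n,J_nS)\big]dt' .
\]
The functionals $\cE$ and $\cD$ are continuous quartic polynomials on $\mathcal W$.
The form $\Gamma$ is cubic in its first argument, linear in the second, and
continuous on $\mathcal W\times H^{-1/8,0}$. Also $J_nS\to S$ boundedly in
$H^{-1/8,0}$. By \eqref{s3} we may pass to the limit for almost every $t$, along a
subsequence. With \eqref{s1} we obtain
\[
\E\big[1_{\{t<\tau\}}\cE(y(t))\big]\le C\|y(0)\|_{L^4}^4
+C(M)\int_0^t\E\big[1_{\{t'<\tau\}}\cE(y(t'))\big]dt' .
\]
Gronwall's lemma gives \eqref{stab} for almost every $t$. Right continuity and
Fatou's lemma extend it to every $t$.

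For uniqueness, we stop both solutions when one of their $X$ norms reaches $M$,
apply \eqref{stab}, and let $M\to\infty$.
\end{proof}

\subsection{Solutions on the original probability space}
As in \cite{TC}, uniqueness for the cut-off system is available only until the
cut-off is activated. We therefore apply the Yamada--Watanabe principle to a
modified path.

We use the principle in the form of Gy\"ongy and Krylov \cite[Lemma 1.1]{GyK}: a
sequence of random variables in a Polish space converges in probability if every
pair of subsequences has a further subsequence whose joint law converges to a
measure carried by the diagonal.

Define a continuous, non-anticipating map of $C([0,\infty);X)$ into itself by
\[
\Psi_M(v)(t)=\chi\Big(\frac2M\sup_{t'\le t}\|v(t')\|_X\Big)\,v(t).
\]

\begin{lemma}\label{strong}
Let $M>3\|\vin\|_X$. Then $\Psi_M(v^n)$ converges in probability in
$C([0,\infty);X)$ to an adapted process $u^M$. Put
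\[
\tau_M=\inf\{t\ge0:\|u^M(t)\|_X\ge M/3\}.
\]
Then $(u^M,\tau_M)$ is a local pathwise solution of \eqref{I}. For every $T$,
$v^n\to u^M$ in probability uniformly on $[0,\tau_M\wedge T]$, and
$\|u^M\|_Y+\|\partial_z^6u^M\|_{L^2}$ is a.s.\ bounded on this interval.
\end{lemma}

\begin{proof}
By Theorem \ref{mart}, any pair of subsequences has a further subsequence that
converges in law to a pair $(v^1,v^2)$ of solutions of \eqref{cut} with the same
noise. Each $v^i$ solves \eqref{I} until its $X$ norm reaches $M$. By Lemma
\ref{stability}, the two hitting times are equal and the solutions agree up to that
time. Thus $\Psi_M(v^1)=\Psi_M(v^2)$, and the Gy\"ongy--Krylov lemma gives the first
claim.

Now $\Psi_M(v^n)=v^n$ up to and including the first time at which $\|v^n\|_X=M/2$.
If $\sup_{t\le T}\|\Psi_M(v^n)-u^M\|_X<M/6$, this time is larger than
$\tau_M\wedge T$. So, with probability tending to one, $v^n=\Psi_M(v^n)$ and
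$\chi_M(v^n)=1$ on $[0,\tau_M\wedge T]$. We can therefore pass to the limit in
probability in the weak form of \eqref{approx} on this interval.

The stopping time $\tau_M$ is positive by continuity. The last claim follows from
Lemma \ref{apriori} and the lower semicontinuity of the norms.
\end{proof}

\section{Proofs of the main theorems}\label{Sec6}

\subsection{The maximal solution: proof of Theorem \ref{main1}}
Part (2) is Lemma \ref{stability}. By the same lemma, the solutions $(u^M,\tau_M)$,
for integers $M>3\|\vin\|_X$, agree on their common intervals. In particular
$\tau_M$ is nondecreasing. Set $\mathbf t=\lim_M\tau_M$, and $v=u^M$ on $[0,\tau_M]$.

On $\{\mathbf t<\infty\}$ we have $\|v(\tau_M)\|_X=M/3$ for every $M$. So
$(v,\mathbf t)$ is maximal, and its regularity is given by Lemma \ref{strong}.

Any other local pathwise solution $(u,\tau)$ agrees with $v$ on every
$[0,\tau\wedge\tau_M]$. It is bounded in $X$ on bounded subintervals of $[0,\tau]$.
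Hence $\tau<\mathbf t$ on $\{\mathbf t<\infty\}$, and $u$ is a restriction of $v$.
\qed

\subsection{Global solutions: proof of Theorem \ref{main2}}
The high norms may grow slowly while a low norm decays. We interpolate between
them, as in the two-tier energy method \cite{GT}. Let $\varepsilon=\|\vin\|_{H^7}$.
We shall choose small absolute constants $M$ and $\rho$. We may assume
$\varepsilon<\rho$, since otherwise the statement is empty for large $C$.

The field $v^n$ solves \eqref{lin} with $S=-\chi_M(v^n)\cP\cN(v^n,v^n)$. By
\eqref{t2}, $\|S\|_{Z_0}\le CM\|(v^n)'\|_{Y_0}$. For small $M$, Lemma \ref{Ylin} then
gives
\[
d\|(v^n)'\|_{Y_0}^p\preceq-pc_1\|(v^n)'\|_{Y_0}^p\,dt
\]
with an absolute constant $c_1>0$. By \eqref{max} and Lemma \ref{apriori}, there is
an event of probability at least $1-C(\varepsilon/\rho)^3$ on which, for all $t\ge0$,
\begin{equation}\label{good}
\|(v^n)'(t)\|_{Y_0}\le\rho e^{-c_1t},\qquad
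\|v^n(t)\|_Y+\|\partial_z^6v^n(t)\|_{L^2}\le2\rho e^{\Lambda t}.
\end{equation}

Let $\vartheta=1/600$. Since $3(1-\vartheta)>3-1/p$, we have
$\|h\|_X\le C\|h\|_{Y_0}^\vartheta\|h\|_Y^{1-\vartheta}$. Put $c_2=\vartheta c_1/4$,
and fix $M$ so small that also $\Lambda\le c_2$. Then \eqref{good} implies
\[
\|(v^n)'(t)\|_X\le C\rho e^{-3c_2t}.
\]

The terms of $\cN(v,v)$ that contain $v^\circ$ have zero horizontal average.
Therefore
\[
\partial_t(v^n)^\circ=\tfrac1n\partial_z^2(v^n)^\circ
-\chi_M(v^n)\,\cN\big((v^n)',(v^n)'\big)^\circ .
\]
For functions of $z$ alone, the $Z_3$ norm controls the $X$ norm. By \eqref{t1},
applied to $(v^n)'$, the last term is at most $C\rho^2e^{-2c_2t}$ in $X$. Hence
$\|(v^n)^\circ(t)\|_X\le C\rho$ for all $t$.

Fix $\rho$ so small that $M>3\|\vin\|_X$ and that, on the event \eqref{good}, $v^n$
belongs to
\[
\mathcal K=\big\{v\in C([0,\infty);X):\ \|v(t)\|_X\le M/4,\ \
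\|v'(t)\|_X\le Me^{-c_2t}\ \text{ for all }t\big\}.
\]
This set is closed, and $\Psi_M$ is the identity on it. Lemma \ref{strong} and the
portmanteau theorem give $P(u^M\in\mathcal K)\ge1-C\varepsilon^3$.

On this event $\tau_M=\infty$, so $\mathbf t=\infty$. Moreover
$\partial_tv^\circ=-\cN(v',v')^\circ$ is $O(e^{-2c_2t})$ in $L^2$. Thus $v^\circ(t)$
converges to a function $U(z)$, and $\|v(t)-U\|_{L^2}\le Ce^{-c_2t}$. The scaling
described in Section \ref{Sec3} gives the statement for general $\kappa$.
\qed

\end{document}
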